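\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}

\title{Definable families and the enumeration of\\
finite $p$-groups of bounded rank}
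\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every prime $p$ and every $r$, the number of groups of order $p^n$ and rank at most $r$ satisfies a linear recurrence in $n$. We do this by interpreting all these groups in a single subanalytic family over $\Q_p$ on which isomorphism is definable. For $p$ large compared with $r$ we establish a Lazard correspondence with no restriction on the nilpotency class, and deduce that the generating functions are uniformly rational in $p$.

As an application, we show that the number of these groups has order of magnitude $n^\beta p^{\alpha n}$, where $\beta$ is an integer and $\alpha$ is a rational number satisfying $\alpha=r^2/4+O(r^{5/3})$.
\end{abstract}

\section{Introduction}

The subject of this paper is the enumeration of finite $p$-groups of bounded rank. The \emph{rank} of a finite group is the least $r$ such that every subgroup can be generated by $r$ elements. For $r\geq 1$, let $f_r(p^n)$ be the number of isomorphism classes of groups of order $p^n$ and rank at most $r$, and set
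\[ Z_{r,p}(t)=\sum_{n\geq 0}f_r(p^n)\,t^n. \]

By the theorems of Higman \cite{Hig} and Sims \cite{Sims}, the number of all groups of order $p^n$ is $p^{2n^3/27+O(n^{8/3})}$, which grows too fast to satisfy a linear recurrence. Du Sautoy \cite{duS00} found that recurrences do hold for two smaller families: the groups of bounded class with a bounded number of generators, and the groups of fixed coclass. Both families have bounded rank. Bounded rank is the finite counterpart of being $p$-adic analytic \cite{LM,DDMS}, so it marks the natural range of $p$-adic methods. This leaves the problem of whether a bound on the rank is enough by itself. Our first theorem settles it.

\begin{theorem}\label{thm:rat}
For every prime $p$ and every $r\geq 1$, the series $Z_{r,p}(t)$ is a rational function over $\Q$. Its denominator may be taken to be a product of factors $1-p^at^b$ with $a\in\Z$ and $b\geq 1$.
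\end{theorem}

\noindent The same holds if we count only the groups satisfying a given first-order sentence; see Corollary~\ref{cor:sub}.

The second theorem describes the dependence on $p$. Finitely many varieties, depending only on $r$, determine $f_r(p^n)$ for all $n$ and all large $p$.

\begin{theorem}\label{thm:unif}
Fix $r$. There are finitely many varieties $X_l$ over $\Z$, rational numbers $q_l$, pairs $(a_j,b_j)\in\Z\times\Z_{\geq0}$ different from $(0,0)$, and an integer $m\geq 0$ such that
\[ Z_{r,p}(t)=\frac{\sum_l q_l\,|X_l(\F_p)|\,t^l}{p^m\prod_j(1-p^{a_j}t^{b_j})} \]
for all sufficiently large $p$. Moreover, the Dirichlet series $\sum_G|G|^{-s}$, taken over the isomorphism classes of finite nilpotent groups of rank at most $r$, has rational abscissa of convergence.
\end{theorem}

The third theorem is an analogue of the Higman--Sims estimate. Here rationality gives the order of magnitude up to a bounded factor.

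\begin{theorem}\label{thm:growth}
For every $p$ and $r$ there are $\alpha\in\Q$, an integer $\beta\geq0$ and constants $c_1,c_2>0$ such that
\[ c_1n^\beta p^{\alpha n}\leq f_r(p^n)\leq c_2n^\beta p^{\alpha n}\qquad\text{for all }n\geq 1. \]
The exponent satisfies
\[ \frac{r(r-3)}{4}\leq\alpha\leq\frac{r(r-1)}{4}+4r^{5/3}. \]
\end{theorem}

\noindent We do not determine the exact value of $\alpha$.

The method comes from Hrushovski, Martin and Rideau \cite{HMR}, and from Cluckers's appendix to their paper. They show that a counting problem has a rational generating function once its objects are the classes of a definable equivalence relation over $\Q_p$. The relation need not come from a group action, and one need know nothing about the volumes of its classes. We use this freedom in full. Our parameters are presentations, our relation is abstract isomorphism, and we have no formula for the measure of the set of presentations of a given group.

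The difficulty is to construct the definable family. In \cite{duS00} the groups being counted are quotients of a fixed $p$-adic analytic group, and definability is inherited from that group. No such group exists here (Remark~\ref{rem:nocover}). We replace it by a \emph{universal collection formula}: one tuple of $p$-adic power series which computes the multiplication in every sufficiently powerful finite $p$-group on $r$ generators, with the structure constants of the group among its variables. This formula depends on $p$. To obtain uniformity we prove that, for $p$ large, $p$-groups of rank at most $r$ correspond exactly to Lie rings (Theorem~\ref{thm:laz}). Since the class is unbounded, this requires dividing by $p$ in a finite Lie ring.

Several earlier results are close to these steps. Du Sautoy \cite{duS93} interpreted a single compact $p$-adic analytic group in the language of Denef and van den Dries \cite{DvdD}. Stasinski and Zordan \cite{SZ} combined this with Cluckers's theorem to count representations. The case of bounded class and number of generators is reproved in \cite[Section~7]{HMR}. Our collection formula is modelled on Hall's polynomials for torsion-free nilpotent groups \cite{Hall}, and on their versions with variable structure constants \cite{LGS}. Lie correspondences were known for groups of class less than $p$ \cite{Laz}, for powerful $p$-central groups with $p\geq5$ \cite{Wei}, and for torsion-free analytic pro-$p$ groups of dimension at most $p$ \cite{GK}. Symonds \cite{Sym} passed from fixed coclass to bounded rank for a different question, the finiteness of the number of cohomology rings, and we use his theorem in proving Theorem~\ref{thm:growth}.

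The paper is organised as follows. Section~\ref{sec:prelim} collects the results we quote. We prove the collection formula in Section~\ref{sec:collect} and deduce Theorem~\ref{thm:rat} in Section~\ref{sec:rat}. Section~\ref{sec:large} treats large primes and contains the proof of Theorem~\ref{thm:unif}. Theorem~\ref{thm:growth} is proved in Section~\ref{sec:growth}, which is independent of Section~\ref{sec:large}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definable equivalence relations}

We write $v$ for the valuation on $\Q_p$. For fixed $p$, \emph{definable} refers to the subanalytic language of \cite{DvdD}. This is the language of valued fields together with a function symbol for each power series over $\Z_p$ whose coefficients tend to $0$, evaluated on tuples from $\Z_p$. \emph{Uniformly definable} means defined in every $\Q_p$ by one parameter-free formula in the language of valued fields.

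\begin{theorem}[Cluckers {\cite[Theorem~A.2]{HMR}}]\label{thm:clu}
Let $(\sim_n)_{n\geq0}$ be a definable family of equivalence relations on nonempty sets $X_n\subseteq\Q_p^d$, and suppose $\sim_n$ has a finite number $a_n$ of classes. Then $\sum a_nt^n$ is rational over $\Q$, with denominator a product of factors $1-p^at^b$, where $a\in\Z$ and $b\geq1$.
\end{theorem}

\begin{theorem}[{\cite[Theorems~6.1 and 1.4]{HMR}}]\label{thm:hmr}
Let $(\sim_{p,n})_{n\geq 0}$ be a uniformly definable family of equivalence relations on subsets of $\Q_p^d$, with finite numbers $a_{p,n}$ of classes, and let $S_p(t)=\sum_n a_{p,n}t^n$. For all sufficiently large $p$, the series $S_p(t)$ is given by one formula of the shape displayed in Theorem~\ref{thm:unif}. If $a_{p,0}=1$ for almost all $p$, then the abscissa of convergence of $\prod_pS_p(p^{-s})$ is rational or $-\infty$.
\end{theorem}

\subsection{Groups of bounded rank}

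We put $[x,y]=x^{-1}y^{-1}xy$ in a group, and write $\gamma_j$ for the terms of the lower central series. If $g=(g_1,\dots,g_h)$ is a tuple in a finite $p$-group and $x\in\Z_p^h$, then $g^x$ means $g_1^{x_1}\cdots g_h^{x_h}$. A finite $p$-group $U$ is \emph{powerful} if $[U,U]\leq U^p$, or $[U,U]\leq U^4$ when $p=2$. Set
\[ k(r)=r\bigl(\lceil\log_2r\rceil+2\bigr). \]
We need the following results of Lubotzky and Mann \cite{LM}; see \cite[Proposition~1.16 and Chapter~2]{DDMS}.

\begin{itemize}
\item[(P1)] A finite $p$-group of rank at most $r$ has a powerful characteristic subgroup of index at most $p^{k(r)-r}$.
\item[(P2)] Let $U$ be powerful and generated by $g=(g_1,\dots,g_r)$. Then $U$ has rank at most $r$. The subgroup $U_n:=U^{p^n}$ is powerful, consists of $p^n$th powers, and equals $\{g^x:x\in p^n\Z_p^r\}$. We have $(U_n)_m=U_{n+m}$ and $[U_n,U_m]\leq U_{n+m+1}$. The Frattini subgroup of $U_n$ is $U_{n+1}$, and the $p$th power map induces a surjective homomorphism $U_n/U_{n+1}\to U_{n+1}/U_{n+2}$.
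\end{itemize}
Taking a composition series above the subgroup in (P1), we deduce:
\begin{itemize}
\item[(P3)] A finite $p$-group of rank at most $r$ is a product of $k(r)$ cyclic subgroups.
\end{itemize}

\subsection{Two formulae}

The Hall--Petrescu formula \cite{Hall} states that for elements $z_1,\dots,z_h$ of a group there are $w_j\in\gamma_j(\langle z_1,\dots,z_h\rangle)$, given by fixed words, such that
\begin{equation}\label{eq:HP}
z_1^t\cdots z_h^t=(z_1\cdots z_h)^t\prod_{j\geq2}w_j^{\binom tj}
\end{equation}
for all integers $t\geq0$. In a finite $p$-group it holds for all $t\in\Z_p$, by continuity. We use it together with the estimate $v(j!)\leq (j-1)/(p-1)\leq j-1$.

Let $\cF=\bigoplus_{n\geq1}\cF_n$ be a free Lie algebra over $\Z_p$, graded by degree. Put
\[ e(n)=\lfloor (n-1)/(p-1)\rfloor. \]
The component of degree $n$ of the Hausdorff series $\Psi(x,y)=\log(\exp x\exp y)$ satisfies
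\begin{equation}\label{eq:BCH}
\Psi_n\in p^{-e(n)}\cF_n;
\end{equation}
see \cite[Chapter~II, \S8.1]{Bou}.

\section{A universal collection formula}\label{sec:collect}

In this section and the next, $p$ and $r$ are fixed.

\begin{definition}
A \emph{marked group} is a finite $p$-group $G$ with a tuple $g\in G^r$ such that the sets $G_n=\{g^x:x\in p^n\Z_p^r\}$ are subgroups and, for all $n,m\geq 0$,
\[ G_0=G,\qquad G_n^p\leq G_{n+1},\qquad [G_n,G_m]\leq G_{n+m+3}. \]
\end{definition}

Let $C_{ij}$ ($1\leq i,j\leq r$), $X$ and $Y$ be $r$-tuples of indeterminates, let $T$ be one more indeterminate, and let $\cA=\Z_p[[C,X,Y,T]]$. A \emph{point} is an assignment $\omega$ of values in $p\Z_p$ to the indeterminates. The ring $\cA$ is compact in the topology given by its maximal ideal, and evaluation at a point is continuous.

Let $S$ be the set of triples $(G,g,\omega)$, taken up to isomorphism, in which $(G,g)$ is a marked group and $\omega$ is a point with
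\begin{equation}\label{eq:rel}
[g_i,g_j]=g^{p^2C_{ij}(\omega)}\qquad\text{for all }i,j.
\end{equation}
Every marked group occurs, since $[g_i,g_j]\in G_3$. The values of $X$, $Y$ and $T$ are unconstrained.

\begin{proposition}\label{prop:collect}
There are $\mu,\nu\in\cA^r$, with zero constant terms, such that for every $(G,g,\omega)\in S$,
\[ g^{X(\omega)}g^{Y(\omega)}=g^{\mu(\omega)}\qquad\text{and}\qquad \bigl(g^{X(\omega)}\bigr)^{T(\omega)}=g^{\nu(\omega)}. \]
\end{proposition}

\begin{proof}
Any solution has zero constant terms, as one sees by taking $G=(\Z/p^M\Z)^r$ and $\omega=0$ for all $M$. Let $S_M\subseteq S$ consist of the triples with $G_M=1$. The pairs $(\mu,\nu)$ that work on $S_M$ form a closed subset of $\cA^{2r}$, and these subsets decrease with $M$. By compactness it suffices to show that each is nonempty. So fix $M$.

Let $\Gamma$ be the Cartesian product of the groups $G$ over all triples in $S_M$, and let $\Gamma_n$ be the product of the subgroups $G_n$. Then $\Gamma_M=1$ and $\Gamma$ is nilpotent. We regard $g_1,\dots,g_r$ as elements of $\Gamma$. For $l\in\Z$, let $\cA_l$ be the set of elements of $p^l\cA$ whose value at every point lies in $\Z_p$; thus $\cA_l=p^l\cA$ if $l\geq0$. For $z\in\Gamma$ and $t\in\cA_l$ we define $z^t$ coordinatewise, so that \eqref{eq:HP} holds for such exponents. If $t\in\cA_l$ and $j\geq2$, then
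\begin{equation}\label{eq:binom}
\binom tj\in\cA_{l-j+1}\ \text{ if }l\geq0,\qquad \binom tj\in\cA_{jl-j+1}\ \text{ if }l<0.
\end{equation}

Let $H_n\leq\Gamma_n$ be generated by the elements $g_i^u$ with $u\in p^n\cA$. For $b\geq0$ put $K_n^{(b)}=H_n\Gamma_{n+b}$. We prove by induction on $b$ that
\begin{equation}\label{eq:filt}
[K_n^{(b)},K_m^{(b)}]\leq K_{n+m+2}^{(b)}\qquad\text{for all }n,m\geq0.
\end{equation}
This holds for $b=0$, because $K_n^{(0)}=\Gamma_n$. Assume it for $b$, and write $K_n=K_n^{(b)}$. These subgroups are normal in $K_0$.

\begin{claim}\label{cl:pow}
Let $n\geq 0$ and $n+l\geq0$, let $t\in\cA_l$ and let $z_1,\dots,z_h\in K_n$. Then $(z_1\cdots z_h)^t\in K_{n+l}$ and $z_1^t\cdots z_h^t\in(z_1\cdots z_h)^tK_{n+l+1}$.
\end{claim}

\begin{proof}
We use descending induction on $n$, the case $n\geq M$ being trivial. In \eqref{eq:HP} we have $w_j\in K_{jn+2(j-1)}$, and this index exceeds $n$. By induction and \eqref{eq:binom}, the factor $w_j^{\binom tj}$ lies in $K_{jn+l+j-1}$ if $l\geq0$, and in $K_{j(n+l)+j-1}$ if $l<0$. Both indices are at least $n+l+1$, which gives the second assertion.

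It is therefore enough to check the first assertion on generators of $K_n$. If $u\in p^n\cA$, then $(g_i^u)^t=g_i^{ut}\in H_{n+l}$. If $z\in\Gamma_{n+b}$, then $z^t\in\Gamma_{n+b+\max(l,0)}\leq K_{n+l}$.
\end{proof}

\begin{claim}\label{cl:comm}
Let $x,y\in K_0$ with $[x,y]\in K_a$, and let $u\in p^n\cA$ with $n\geq0$. Then $[x^u,y]\equiv[x,y]^u$ modulo $K_{a+n+1}$.
\end{claim}

\begin{proof}
Put $c=[x,y]$, so that $[x^u,y]=x^{-u}(xc)^u$. The derived group of $\langle x,c\rangle$ is the normal closure of $[x,c]\in K_{a+2}$. Hence $\gamma_j(\langle x,c\rangle)\leq K_{a+2(j-1)}$ for $j\geq2$. Apply \eqref{eq:HP} to $x$ and $c$. By Claim~\ref{cl:pow} and \eqref{eq:binom}, the factor $w_j^{\binom uj}$ lies in $K_{a+n+j-1}$.
\end{proof}

Now let $u\in p^n\cA$ and $u'\in p^m\cA$. By \eqref{eq:rel} we have $[g_i,g_j]\in K_2$. The two claims show that $[g_j,g_i^u]$ lies in $K_{n+2}$ and is congruent to $[g_i,g_j]^{-u}$ modulo $K_{n+3}$. Applying them again, we find that
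\[ [g_j^{u'},g_i^u]\equiv[g_j,g_i^u]^{u'}\equiv[g_i,g_j]^{-uu'}\equiv g^{-p^2uu'C_{ij}}\pmod{K_{n+m+3}}. \]
The last element belongs to $H_{n+m+2}$, and $K_{n+m+3}\leq K^{(b+1)}_{n+m+2}$. We also have $[\Gamma_{n+b+1},\Gamma_m]\leq K^{(b+1)}_{n+m+2}$, and likewise with $n$ and $m$ interchanged. So the commutators of the generators of $K_n^{(b+1)}$ with those of $K_m^{(b+1)}$ lie in $K_{n+m+2}^{(b+1)}$. These generating sets are closed under inversion, so the case $m=0$ shows that each $K_n^{(b+1)}$ is normal in $K_0^{(b+1)}$. Now \eqref{eq:filt} follows for $b+1$.

Finally take $b=M$, so that $K_n=H_n$. Then $H_n/H_{n+1}$ is central in $H_0/H_{n+1}$, so every element of $H_n$ is congruent modulo $H_{n+1}$ to some $g^{u'}$ with $u'\in p^n\cA^r$. Thus if $z\equiv g^u$ modulo $H_n$, where $z\in H_0$ and $u\in\cA^r$, then $z\equiv g^ug^{u'}\equiv g^{u+u'}$ modulo $H_{n+1}$ for such a $u'$. As $H_M=1$, every element of $H_0$ has the form $g^u$ with $u\in\cA^r$. The element $g^Xg^Y$ lies in $H_0$, and so does $(g^X)^T$ by Claim~\ref{cl:pow}. This gives $\mu$ and $\nu$ on $S_M$.
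\end{proof}

\begin{remark}
We do not assert that $\mu$ is associative for all values of $C$. The consistency of a presentation will be imposed afterwards, as a first-order condition.
\end{remark}

\section{Rationality}\label{sec:rat}

We first choose coordinates in which equality is easy to describe. Bases of this kind are familiar in the theory of powerful groups.

\begin{lemma}\label{lem:basis}
Let $U$ be a powerful $p$-group of rank at most $r$, and let $V=U_2$. There are $g\in V^r$ and integers $n_i\geq0$ such that $(V,g)$ is a marked group and $g^x=g^y$ if and only if $x_i\equiv y_i\bmod p^{n_i}$ for all $i$.
\end{lemma}

\begin{proof}
By (P2), every generating $r$-tuple makes $V$ a marked group, with $V_n=U_{n+2}$. Choose a basis of $V/V_1$ adapted to the chain of kernels of the power maps $V/V_1\to V_n/V_{n+1}$. Let $n_i$ be the least $n$ for which the $i$th basis vector lies in the kernel. These maps are surjective, so $|V|=\prod p^{n_i}$.

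Let $z$ be a lift of the $i$th basis vector and put $t=p^{n_i}$. Then $z^t\in V_{n_i+a}$ for some $a\geq1$, so $z^t=h^t$ with $h\in V_a$. Apply \eqref{eq:HP} to $z$ and $h^{-1}$. We have $w_j\in V_{a+3(j-1)}$ and $v\bigl(\binom tj\bigr)\geq n_i-j+1$, so $(zh^{-1})^t\in V_{n_i+a+1}$. Repeating this, we reach a lift $g_i$ with $g_i^t=1$.

Complete the tuple to length $r$ by taking $g_i=1$ and $n_i=0$. Then $x\mapsto g^x$ induces a surjection $\prod\Z/p^{n_i}\Z\to V$ between sets of the same size.
\end{proof}

A \emph{definable family of finite $p$-groups} consists of a definable parameter set $\Theta$ and definable families of sets $D_\theta$, equivalence relations on $D_\theta$ and binary operations on $D_\theta$, such that each operation makes the quotient of $D_\theta$ into a finite $p$-group $G_\theta$. Finite data are coded by integers in $\Q_p$.

\begin{theorem}\label{thm:interp}
There is a definable family $(G_\theta)_{\theta\in\Theta}$ whose members are, up to isomorphism, exactly the finite $p$-groups of rank at most $r$, and for which the following are definable:
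\begin{itemize}
\item[(i)] the function $\theta\mapsto\log_p|G_\theta|$;
\item[(ii)] the maps $G_\theta\times\Z_p\to G_\theta$, $(z,t)\mapsto z^t$, as a family;
\item[(iii)] the relation $G_\theta\cong G_{\theta'}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $G$ have rank at most $r$. Take $U$ as in (P1) and $(V,g)$ as in Lemma~\ref{lem:basis}. Put $B=p\Z_p^r$ and $N=V_1=\{g^x:x\in B\}$. Then $N$ is normal in $G$, of index $q\leq p^{k(r)+2r}$. Choose a transversal $\tau_1=1,\tau_2,\dots,\tau_q$. We attach to $G$ the tuple $\theta$ consisting of:
\begin{itemize}
\item vectors $c_{ij}\in B$ with $[g_i,g_j]=g^{p^2c_{ij}}$;
\item the nonzero elements $m_i=p^{\max(n_i,1)}$ of $p\Z_p$;
\item the number $q$ and the multiplication table $(a,b)\mapsto a\cdot b$ of $G/N$;
\item vectors $\sigma_{ai},\rho_{ab}\in B$ with $\tau_ag_i^p\tau_a^{-1}=g^{\sigma_{ai}}$ and $\tau_a\tau_b=g^{\rho_{ab}}\tau_{a\cdot b}$.
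\end{itemize}

Now let $\theta$ be any tuple of this shape, with $q$ a power of $p$ within the same bound. For $x,y\in B$ put $x\circ y=\mu(c,x,y,0)\in B$. Longer products are bracketed from the left. For $t\in\Z_p$ with residue $t_0\in\{0,\dots,p-1\}$, let $x^{[t]}$ be the $\circ$-product of $t_0$ copies of $x$ and of $\nu(c,x,0,t-t_0)$. These functions are definable, since multiplying every variable by $p$ turns an element of $\cA$ into a series whose coefficients tend to $0$.

On $D_\theta=B\times\{1,\dots,q\}$, call $(x,a)$ and $(y,b)$ equivalent if $a=b$ and $x_i\equiv y_i\bmod m_i$ for all $i$. Define
\[ (x,a)(y,b)=\bigl(x\circ\sigma_{a1}^{[y_1/p]}\circ\cdots\circ\sigma_{ar}^{[y_r/p]}\circ\rho_{ab},\ a\cdot b\bigr). \]
For $z\in D_\theta$ and $t=t_0+qt'\in\Z_p$ with $t_0\in\{0,\dots,q-1\}$ and $t'\in\Z_p$, let $x$ be the first component of $z^q$. Let $P(z,t)$ be the product of $t_0$ copies of $z$ and of $(x^{[t']},1)$. If $\theta$ is attached to $G$, then by Proposition~\ref{prop:collect} the map $(x,a)\mapsto g^x\tau_a$ identifies the quotient of $D_\theta$ with $G$, and $P$ with the power map.

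Let $\Theta_0$ be the set of tuples $\theta$ with the following properties: the multiplication and $P$ respect the equivalence relation; the quotient $G_\theta$ is a group; and in $G_\theta$ each function $t\mapsto P(z,t)$ is locally constant, with $P(z,0)=1$ and $P(z,t+1)=P(z,t)z$. These are first-order conditions. For $\theta\in\Theta_0$ we have $|G_\theta|=q\prod_i p^{v(m_i)-1}$. Moreover $P(z,t)=z^t$, because the non-negative integers are dense in $\Z_p$. This gives (i) and (ii).

Next we cut out the groups of rank at most $r$. Put $k=k(r+1)$. Call a subgroup \emph{short} if it equals $\{z^x:x\in\Z_p^k\}$ for some $k$-tuple $z$. By (ii), we can quantify over short subgroups. Consider the following condition:
\begin{quote}
every short subgroup $H$ contains $r$ elements that do not all lie in a proper short subgroup of $H$.
\end{quote}
It holds if $G_\theta$ has rank at most $r$. Otherwise, let $H$ be a minimal subgroup that cannot be generated by $r$ elements. Its maximal subgroups have index $p$ and rank at most $r$, so $H$ has rank $r+1$. By (P3) all subgroups of $H$ are short, and the condition fails. It therefore defines the required subset $\Theta\subseteq\Theta_0$.

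Finally, by (P3), $G_\theta\cong G_{\theta'}$ if and only if there are $z\in G_\theta^k$ and $z'\in G_{\theta'}^k$ such that $\{(z^x,(z')^x):x\in\Z_p^k\}$ is the graph of an isomorphism. This is a first-order condition by (ii), which proves (iii).
\end{proof}

\begin{corollary}\label{cor:sub}
Let $\mathcal C$ be an isomorphism-closed class of $p$-groups of rank at most $r$ such that $\{\theta:G_\theta\in\mathcal C\}$ is definable. For instance, $\mathcal C$ may consist of those that satisfy a given sentence in the language of groups. If $a_n$ is the number of isomorphism classes of groups of order $p^n$ in $\mathcal C$, then $\sum a_nt^n$ is rational, with denominator as in Theorem~\ref{thm:rat}.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:clu} to the isomorphism relation on the sets
$\{\theta:G_\theta\in\mathcal C,\ |G_\theta|=p^n\}$. To ensure that they are nonempty we adjoin one extra class to each, which adds $1/(1-t)$ to the series.
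\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
Take $\mathcal C$ to be the class of all finite $p$-groups of rank at most $r$.
\end{proof}

\begin{remark}
Corollary~\ref{cor:sub} applies to the powerful $p$-groups on at most $r$ generators. These are the groups of rank at most $r$ in which every commutator is a $p$th power, or a fourth power when $p=2$. It also recovers du Sautoy's rationality theorem for groups of bounded class with a bounded number of generators, since generation can be expressed using short subgroups.
\end{remark}

\begin{remark}\label{rem:nocover}
For $r\geq3$, no $p$-adic analytic pro-$p$ group maps onto all finite $p$-groups of rank at most $r$. Being finitely generated, such a group would map onto every pro-$p$ group $\Z_p^2\rtimes\Z_p$ in which a generator acts with eigenvalues $1+p^2$ and $(1+p^2)^\lambda$, where $\lambda\in\Z_p$. Its Lie algebra would then have one-dimensional composition factors with characters $\chi\neq0$ and $\lambda\chi$. This is possible for only finitely many $\lambda$.
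\end{remark}

\section{The case of large primes}\label{sec:large}

Let $\cN_d$ be the category of finite nilpotent Lie rings of $p$-power order whose additive group can be generated by $d$ elements. Throughout this section,
\[ k=k(r),\qquad d=2k,\qquad p>5d^2. \]

\begin{theorem}\label{thm:laz}
There is a functor $\Exp$ from $\cN_d$ to finite $p$-groups, preserving underlying sets, with the following properties.
\begin{itemize}
\item[(i)] The subgroups of $\Exp(L)$ are exactly the Lie subrings of $L$.
\item[(ii)] For $L,L'\in\cN_k$, every homomorphism $\Exp(L)\to\Exp(L')$ is a Lie homomorphism.
\item[(iii)] Every finite $p$-group of rank at most $r$ is isomorphic to $\Exp(L)$ for some $L\in\cN_k$.
\end{itemize}
\end{theorem}

\subsection{Dividing by $p$}

Given $L\in\cN_d$, choose a surjection $\pi\colon\tL\to L$ from a free $\Z_p$-module of minimal rank. Its kernel $\Lambda$ is contained in $p\tL$. Lift the bracket to an alternating bilinear map on $\tL$. Then $[\tL,\Lambda]\subseteq\Lambda$. The Jacobi identity may fail in $\tL$, but the Jacobi expression takes its values in $\Lambda$.

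Say that an element of a $\Z_p$-module \emph{has weight $n$} if it is divisible by $p^a$ for some integer $a\geq\max(0,(n-d)/2d)$. Every element has weight $1$, and linear maps preserve the property of having weight $n$.

\begin{lemma}\label{lem:tree}
\begin{itemize}
\item[(a)] A product of $n$ elements of $\tL$, with any bracketing, has weight $n$. It lies in $p^{e(n)}\tL$, and in $p^{e(n)}\Lambda$ if $n$ is large enough.
\item[(b)] Let $\phi$ be a $\Z_p$-multilinear map with $j\leq3$ arguments and with values in $\Lambda$. Suppose that $y_i$ has weight $n_i$, with $y_1,\dots,y_h\in\tL$, and put $n=n_1+\dots+n_{h+j}$. Then
\[ (\ad y_1)\cdots(\ad y_h)\,\phi(y_{h+1},\dots,y_{h+j})\in p^{e(n)}\Lambda. \]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The Lie algebra $\tL/p\tL=L/pL$ is nilpotent of dimension at most $d$, so every product with more than $d$ factors lies in $p\tL$. If $n>d$, choose a minimal subproduct with more than $d$ factors. It has at most $2d$ factors and equals $py$ for some $y$. Replacing it by $y$ and using induction on $n$, we see that the whole product has weight $n$.

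If $n<p$, then $e(n)=0$. If $n\geq p$, then $(n-d)/2d\geq 2n/5d$, whereas $e(n)\leq n/5d^2$. The remaining assertions follow, because $\Lambda$ has finite index in $\tL$.

(b) By (a), long products of operators $\ad y$ map $\tL$ into $p\Lambda$. These operators therefore generate a nilpotent algebra on $\Lambda/p\Lambda$. This space has dimension at most $d$, so any product of $d$ of them maps $\Lambda$ into $p\Lambda$.

Let $a_i$ be the exponent given by the weight of $y_i$. Our element lies in $p^b\Lambda$, where $b=\lfloor h/d\rfloor+\sum a_i$. Now
\[ n\leq 2d\sum a_i+(h+3)d\leq 2d^2b+3d^2. \]
If $n\geq p>5d^2$, this gives $b\geq n/5d^2\geq e(n)$. If $n<p$, there is nothing to prove.
\end{proof}

Write the free Lie algebra on a finite set as $\cF=\cM/J$, where $\cM$ is the free $\Z_p$-algebra with an alternating product and $J$ is the ideal generated by the Jacobi expressions. Let
\[ \cF'=\prod_{n\geq1}p^{-e(n)}\cF_n. \]
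Substituting such series into one another gives another such series, since $e(n)+\sum_{i=1}^ne(n_i)\leq e(\sum_i n_i)$.

Given $w\in\cF'$ and a tuple $x$ in $L$, lift $w$ to $\widetilde w\in\prod p^{-e(n)}\cM_n$ and lift $x$ to a tuple $\widetilde x$ in $\tL$. Put
\[ w_L(x)=\sum_n\pi\bigl(\widetilde w_n(\widetilde x)\bigr). \]
By Lemma~\ref{lem:tree}(a), every term is defined and almost all terms vanish.

\begin{lemma}\label{lem:eval}
The element $w_L(x)$ is independent of all choices. These operations commute with homomorphisms in $\cN_d$ and are compatible with substitution.
\end{lemma}

\begin{proof}
First fix $\tL$ and its bracket. Changing $\widetilde x$ changes a monomial of degree $n$ by a sum of monomials each having a factor in $\Lambda$. These lie in $p^{e(n)}\Lambda$, by Lemma~\ref{lem:tree}(b) with $\phi$ the identity of $\Lambda$. Since $\cF_n$ is torsion-free, two choices of $\widetilde w_n$ differ by an element of $p^{-e(n)}J_n$. Such an element takes values in $\Lambda$, by Lemma~\ref{lem:tree}(b) with $\phi$ the Jacobi expression. Compatibility with substitution now follows by composing lifts in $\tL[1/p]$.

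Let $f\colon L\to L'$ be a homomorphism, and lift it to a linear map $\widetilde f\colon\tL\to\tL'$. The bilinear map
\[ \phi(y,y')=\widetilde f[y,y']-[\widetilde fy,\widetilde fy'] \]
takes values in $\Lambda'$. Let $u$ be a monomial of degree $n$. Moving $\widetilde f$ through one bracket at a time writes $\widetilde f(u(\widetilde x))-u(\widetilde f\widetilde x)$ as a sum of expressions of the form in Lemma~\ref{lem:tree}(b), each of total weight $n$. So this difference lies in $p^{e(n)}\Lambda'$, and $f(w_L(x))=w_{L'}(f(x))$. Taking $f$ to be the identity shows that the choice of $\tL$ and of its bracket does not matter.
\end{proof}

By \eqref{eq:BCH} we have $\Psi\in\cF'$. We define $\Exp(L)$ to be the set $L$ with the product $\Psi_L(x,y)$. By Lemma~\ref{lem:eval}, the formal identities satisfied by $\Psi$ hold in $L$. Hence $\Exp$ is a functor to groups, and the $n$th power of $x$ in $\Exp(L)$ is $nx$. The functor preserves direct products, and takes subrings to subgroups.

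\subsection{Exponentials and logarithms}

Call a monic polynomial $\chi\in\Z_p[T]$ \emph{distinguished} if $\chi\equiv T^{\deg\chi}\bmod p$. Let $R_\chi=\Z_p[T]/(\chi)$. We have $T^{\deg\chi}\in pR_\chi$. So if $\deg\chi<p-1$, the series $\exp T$ and $\log(1+T)$ converge in the torsion-free ring $R_\chi$.

Suppose an endomorphism $D$ of a $\Z_p$-module is killed by a distinguished polynomial $\chi$ of degree at most $d^2$. Define $\exp D$ and $\log(1+D)$ as the images of these two elements of $R_\chi$. They are polynomials in $D$ over $\Z_p$. Since $2d^2<p-1$, two choices $\chi,\chi'$ can be compared in $R_{\chi\chi'}$. This shows that the definitions do not depend on $\chi$. It also shows that a linear map intertwining two such endomorphisms intertwines their exponentials and their logarithms.

A nilpotent endomorphism of the additive group of $L\in\cN_d$ is killed by a distinguished polynomial of degree at most $d$, namely the characteristic polynomial of a lift to $\tL$.

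\begin{lemma}\label{lem:explog}
Let $L\in\cN_d$.
\begin{itemize}
\item[(a)] The maps $\exp$ and $\log$ are inverse bijections between nilpotent and unipotent endomorphisms of the additive group of $L$.
\item[(b)] The logarithm of a unipotent Lie automorphism is a derivation.
\item[(c)] In $\Exp(L)$ we have $xyx^{-1}=(\exp\ad x)(y)$. An additive subgroup that is invariant under conjugation by $x$ is invariant under $\ad x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\chi$ be distinguished of degree at most $d$. Its roots lie in the disc $v>1/(p-1)$. On this disc $\exp T-1$ and $\log(1+T)$ are inverse analytic maps that preserve valuations. So the corresponding elements of $R_\chi$ have distinguished characteristic polynomials of the same degree as $\chi$. The two inversion identities hold in $R_\chi[1/p]$, hence in $R_\chi$, hence on $L$.

(b) Let $\vartheta$ be the automorphism, with $\chi(\vartheta-1)=0$. The ring $R_\chi\otimes R_\chi$ acts on $L\otimes L$, and $\vartheta\otimes\vartheta-1$ is the image of $(1+T_1)(1+T_2)-1$. This element has a distinguished characteristic polynomial of degree at most $d^2$. Computing in $R_\chi\otimes R_\chi$ gives
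\[ \log(\vartheta\otimes\vartheta)=\log\vartheta\otimes1+1\otimes\log\vartheta. \]
The bracket $L\otimes L\to L$ intertwines $\vartheta\otimes\vartheta$ with $\vartheta$, so it intertwines their logarithms.

(c) The formal identity for conjugation shows that $xyx^{-1}$ is the image of $\sum_j(\ad\widetilde x)^j\widetilde y/j!$. Taking $\chi$ to be the characteristic polynomial of $\ad\widetilde x$ gives the first assertion. The second follows because, by (a), $\ad x$ is a polynomial in $\exp\ad x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laz}]
(i) We show by induction on $|H|$ that a subgroup $H$ is a subring. If $H\neq1$, write $H=\langle N,x\rangle$ with $N$ normal of index $p$. Then $N$ is a subring, it is invariant under $\ad x$ by Lemma~\ref{lem:explog}(c), and it contains $x^p=px$. So $N+\Z x$ is a subring of order $p|N|$. It is a subgroup containing $N$ and $x$, and hence equals $H$.

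(ii) Apply (i) to the graph of the homomorphism, which is a subgroup of $\Exp(L\times L')$.

(iii) We use induction on the order of the group $G$. If $G\neq1$, write $G=\langle N,x\rangle$ with $N$ normal of index $p$, and identify $N$ with $\Exp(L)$ for some $L\in\cN_k$. By (ii), the map $\vartheta\colon y\mapsto xyx^{-1}$ is a Lie automorphism of $L$. It has $p$-power order, so it is unipotent. By Lemma~\ref{lem:explog}, $D=\log\vartheta$ is a nilpotent derivation.

Form the semidirect sum $L_1=L\oplus(\Z/|G|\Z)\delta$, with $[\delta,y]=Dy$. It is nilpotent, because $D$ acts nilpotently on each lower central factor of $L$. Hence $L_1\in\cN_{k+1}\subseteq\cN_d$. The group $\Exp(L_1)$ is $N\rtimes\langle\delta\rangle$, where $\delta$ acts as $\exp D=\vartheta$. It therefore maps onto $G$, with $\delta\mapsto x$. The kernel $I$ is an ideal, by (i) and Lemma~\ref{lem:explog}(c). Thus $G\cong\Exp(L_2)$, where $L_2=L_1/I$.

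Lastly, $\Exp(L_2/pL_2)$ is a quotient of $G$ of exponent dividing $p$. By (P3) it has order at most $p^k$, so $L_2\in\cN_k$.
\end{proof}

\subsection{Uniformity}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
For $p>5d^2$, Theorem~\ref{thm:laz} shows that $f_r(p^n)$ is the number of isomorphism classes of Lie rings $L\in\cN_k$ of order $p^n$ all of whose subrings can be generated by $r$ elements.

Such a ring is described by nonzero $m_1,\dots,m_k\in\Z_p$ with $v(m_1\cdots m_k)=n$, together with $k^3$ structure constants in $\Z_p$ for a bracket on $L=\bigoplus\Z_p/m_i\Z_p$. The conditions that the bracket be well defined and be a Lie bracket are uniformly definable. So is nilpotency, which says that all products of $k+1$ elements lie in $pL$. Every additive subgroup is the $\Z_p$-span of $k$ elements, so we can quantify over subrings and express the condition on generators. Isomorphisms are given by $k\times k$ matrices over $\Z_p$, so the isomorphism relation is uniformly definable too.

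For the finitely many primes $p\leq5d^2$, we alter the formulae so that they define one point when $n=0$ and the empty set otherwise. Theorem~\ref{thm:hmr} now gives the first assertion.

A finite nilpotent group has rank at most $r$ if and only if all its Sylow subgroups do. The Dirichlet series in the statement is therefore $\prod_pZ_{r,p}(p^{-s})$. By Theorem~\ref{thm:hmr}, the abscissa of the product over $p>5d^2$ is rational or $-\infty$. Each remaining factor has rational abscissa, by Theorem~\ref{thm:rat} and the fact that $f_r(p^n)\geq1$. All coefficients are non-negative, so the abscissa of the whole product is the largest of these finitely many numbers.
\end{proof}

\begin{remark}
Theorem~\ref{thm:unif} does not say that $f_r(p^n)$ is polynomial in $p$ on residue classes. For the failure of such behaviour in a related counting problem, see \cite{duSL}.
\end{remark}

\section{The rate of growth}\label{sec:growth}

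We return to an arbitrary fixed prime $p$. Constants in this section may depend on $p$ and $r$.

\subsection{Reduction to Lie rings}

We use three further results.
\begin{itemize}
\item[(a)] The finite $p$-groups of rank at most a given bound have only finitely many graded cohomology rings $H^*(-,\F_p)$, up to isomorphism \cite{Sym}.
\item[(b)] For a finite $p$-group $P$, the minimal primes of $H^*(P,\F_p)$ correspond bijectively to the conjugacy classes of maximal elementary abelian subgroups of $P$ \cite{Qui}.
\item[(c)] A $p$-group of automorphisms of a finite $p$-group of rank at most $r$ has rank bounded in terms of $r$ \cite[Lemma~2.1]{SS}.
\end{itemize}

\begin{lemma}\label{lem:ext}
There is a constant $C\geq2$ with the following property. For each $p$-group $N$ of rank at most $r$, at most $C$ isomorphism classes of groups contain $N$ as a subgroup of index $p$ or map onto $N$ with kernel of order $p$.
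\end{lemma}

\begin{proof}
The groups of the second kind are central extensions. Their number is at most $|H^2(N,\F_p)|$, which is bounded by (a).

A group of the first kind gives a homomorphism $\Z/p\Z\to\Out(N)$. Each homomorphism arises from at most $|H^2(\Z/p\Z,Z(N))|\leq p^r$ extensions, and conjugate homomorphisms give the same groups. It remains to bound the number of conjugacy classes of elements of order $p$ in a Sylow $p$-subgroup $P$ of $\Out(N)$. By (c), $P$ has bounded rank, so its elementary abelian subgroups have bounded order. By (a) and (b), the maximal ones fall into a bounded number of conjugacy classes.
\end{proof}

Let $L$ be a Lie algebra over $\Z_p$ that is finitely generated as a module. We write $E(L)$ for the set $L$ with the group law given by the series $p^{-2}\Psi(p^2x,p^2y)$. By \eqref{eq:BCH}, the term of degree $n$ lies in $p^{n-1}\cF_n$, so no division is involved and $E$ is a functor. The group $E(L/pL)$ is just the additive group of $L/pL$. So if $L$ is finite and $E(L)$ has rank at most $r$, then the additive group of $L$ can be generated by $r$ elements.

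The next lemma is a standard kind of application of the Mal'cev correspondence; compare \cite[Chapter~6]{Seg}.

\begin{lemma}\label{lem:malcev}
For each $c$ there is $b$ such that every $p$-group $N$ of rank at most $r$ and class at most $c$ has a section of the form $E(L)$ with $|L|\geq p^{-b}|N|$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be the free nilpotent Lie algebra over $\Q_p$ of class $c$ on $r$ generators, and let $h$ be its dimension. Regard the free nilpotent pro-$p$ group $F$ of class $c$ on $r$ generators as a compact open subgroup of $(\mathfrak q,\Psi)$. Write $N=F/R$. Let $\mathfrak f$ and $\mathfrak r$ be the $\Z_p$-spans of $F$ and $R$.

Every element of the rational Mal'cev completion of a free nilpotent group has a positive power in that group. Hence there is an integer $m\geq1$, depending only on $c$ and $h$, such that $m(x_1+\dots+x_h)$ is given in class $c$ by a group word in the $x_i$. The lattice $\mathfrak r$ has a basis contained in $R$, and $R$ is closed under multiplication by $\Z_p$. So every element of $\mathfrak r$ is a sum of $h$ elements of $R$, and $m\mathfrak r\subseteq R$. In the same way $m\mathfrak f\subseteq F$.

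For $x\in F$, the map $\Ad x$ preserves $\mathfrak f$ and $\mathfrak r$, and $\ad x=\log\Ad x$ is a polynomial in $\Ad x$ with denominators dividing $c!$. Put $j=v(m\cdot c!)$. Then $p^j[\ ,\ ]$ is a Lie bracket on $\mathfrak f$ for which $\mathfrak r$ is an ideal. With this bracket, $x\mapsto p^{j+2}x$ is a homomorphism $E(\mathfrak f)\to F$ taking $\mathfrak r$ into $R$. Its image is open and does not depend on $N$.

We obtain a homomorphism $E(\mathfrak f/\mathfrak r)\to N$ whose image has bounded index. Since $R\subseteq\mathfrak r$, its kernel lies in the ideal $I$ of elements of $\mathfrak f/\mathfrak r$ killed by $p^{j+2}$. We have $|I|\leq p^{(j+2)h}$, so we may take $L=(\mathfrak f/\mathfrak r)/I$.
\end{proof}

\subsection{Counting brackets}

Put $\gamma=r(r-1)/4+4r^{5/3}$. The following argument borrows from Sims \cite{Sims} the idea that a few generators can determine much of the multiplication.

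\begin{lemma}\label{lem:count}
The number of isomorphism classes of Lie rings of order $p^n$ whose additive group can be generated by $r$ elements is $O\bigl((n+1)^rp^{\gamma n}\bigr)$.
\end{lemma}

\begin{proof}
There are at most $(n+1)^r$ choices for the additive group $A$. Fix one, with generators $x_1,\dots,x_r$. Divide the generators into at most $u=\lceil r^{1/3}\rceil$ blocks, each of size at most $w=\lceil r^{2/3}\rceil$. Given a Lie bracket on $A$, let $H_{ab}$ be the subring generated by the $a$th and $b$th blocks, where $a=b$ is allowed. We distinguish two cases.

Suppose first that $|H_{ab}|\leq p^{n/2}$ for all $a,b$. There are at most $p^{rn}$ choices for each additive subgroup $H_{ab}$. Once these are chosen, there are at most $p^{n/2}$ choices for each $[x_i,x_j]$ with $i<j$. So there are at most $p^{(u^2r+r(r-1)/4)n}$ brackets of this kind.

Now suppose that $H=H_{ab}$ has order greater than $p^{n/2}$ for some $a,b$. There are at most $u^2p^{2wrn}$ choices for $a$, $b$ and the maps $\ad x_i$ with $x_i$ in these two blocks. These data determine the iterated brackets of those $x_i$, and hence $H$. By the Jacobi identity they also determine $\ad y$ for every $y\in H$. Two brackets with the same data therefore differ by an element of $\Hom(\bigwedge^2(A/H),A)$. If $A/H\cong\bigoplus_{i=1}^r\Z/p^{m_i}\Z$, then
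\[ \log_p\Bigl|{\textstyle\bigwedge^2}(A/H)\Bigr|=\sum_{i<j}\min(m_i,m_j)\leq\frac{r-1}{2}\sum_im_i\leq\frac{(r-1)n}{4}. \]
Also $|\Hom(B,A)|\leq|B|^r$ for every finite abelian group $B$. So there are at most $u^2p^{(2wr+r(r-1)/4)n}$ brackets of the second kind.

Both $u^2r$ and $2wr$ are at most $4r^{5/3}$, and the lemma follows.
\end{proof}

For the lower bound we use groups of class at most two, as Higman \cite{Hig} did. In our groups the same $r$ cyclic factors carry both the generators and the commutators.

\begin{lemma}\label{lem:lower}
If $m\geq2$ and $n=2mr$, then $f_r(p^n)\geq p^{r(r-3)n/4}$.
\end{lemma}

\begin{proof}
Let $A=(\Z/p^{2m}\Z)^r$, with standard basis $g_1,\dots,g_r$. Choose vectors $b_{ij}\in(\Z/p^m\Z)^r$ for $i>j$, and define
\[ x*y=x+y+p^m\sum_{i>j}x_iy_jb_{ij}. \]
Since $p^{2m}A=0$, this is a group law; call the group $G_b$. In $G_b$ we have $g^x=x$ for all $x$. The subgroup $p^mA$ is central and equals $G_b^{p^m}$, and the quotient by it is abelian. So $G_b$ is powerful, and has rank at most $r$ by (P2). Moreover, $b_{ij}$ is the unique vector satisfying
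\[ [g_i,g_j]=g^{p^mb_{ij}}. \]
Both sides are unchanged if the $g_i$ are multiplied by elements of $G_b^{p^m}$. Hence $b$ is determined by the abstract group $G_b$ together with an $r$-tuple in $G_b/G_b^{p^m}$. Each isomorphism class thus arises from at most $p^{mr^2}$ of the $p^{mr^2(r-1)/2}$ choices of $b$. This leaves at least $p^{mr^2(r-3)/2}$ classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Write $a_n=f_r(p^n)$. By Theorem~\ref{thm:rat}, for large $n$ we have $a_n=\sum_\lambda P_\lambda(n)\lambda^n$. Here the sum is finite, the $P_\lambda$ are nonzero polynomials, and each $|\lambda|$ is a rational power of $p$. The sum is nonempty since $a_n\geq1$. Let $p^\alpha$ be the largest value of $|\lambda|$. Among the $\lambda$ of this modulus choose $\lambda_0$ with $\beta=\deg P_{\lambda_0}$ maximal. Then $a_n=O(n^\beta p^{\alpha n})$.

There is a polynomial in the shift operator, say of degree $w$, which kills the terms with $\lambda\neq\lambda_0$ and does not vanish at $\lambda_0$. It takes $(a_n)$ to a sequence that is eventually $Q(n)\lambda_0^n$ with $\deg Q=\beta$. So $\max(a_n,\dots,a_{n+w})$ is bounded below by a positive multiple of $n^\beta p^{\alpha n}$. Lemma~\ref{lem:ext} gives $a_{n+1}\leq Ca_n$, so the same is true of $a_n$. This proves the first assertion. Lemma~\ref{lem:lower} now gives $\alpha\geq r(r-3)/4$.

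For the upper bound, fix $c\geq1$ and let $b$ be given by Lemma~\ref{lem:malcev}. Let $G$ have order $p^n$ and rank at most $r$, take $U$ as in (P1), and put $j=\lceil n/c\rceil$. By (P2), $\gamma_{c+1}(U_j)\leq U_n=1$, and $U_j$ has index at most $p^{k(r)+rj}$ in $G$. So $G$ has a section $E(L)$ of order at least $p^{n-l}$, where $l=k(r)+rj+b$. The additive group of $L$ can be generated by $r$ elements.

We recover $G$ from $E(L)$ in at most $l$ steps of the two kinds in Lemma~\ref{lem:ext}. The intermediate groups are sections of $G$, so they have rank at most $r$. By Lemma~\ref{lem:count},
\[ a_n=O\bigl(C^{l+1}(n+1)^{r+1}p^{\gamma n}\bigr). \]
Hence $\alpha\leq\gamma+(r/c)\log_pC$. The constant $C$ does not depend on $c$, so letting $c\to\infty$ gives $\alpha\leq\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bou} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 1--3}, Springer, 1989.

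\bibitem{DvdD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. (2) \textbf{128} (1988), 79--138.

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{duS93} M. P. F. du Sautoy, \emph{Finitely generated groups, $p$-adic analytic groups and Poincar\'e series}, Ann. of Math. (2) \textbf{137} (1993), 639--670.

\bibitem{duS00} M. P. F. du Sautoy, \emph{Counting $p$-groups and nilpotent groups}, Publ. Math. IH\'ES \textbf{92} (2000), 63--112.

\bibitem{duSL} M. du Sautoy and S. Lee, \emph{Non-PORC ideal counting in two-generator free nilpotent Lie rings}, arXiv:2611.37339.

\bibitem{GK} J. Gonz\'alez-S\'anchez and B. Klopsch, \emph{Analytic pro-$p$ groups of small dimensions}, J. Group Theory \textbf{12} (2009), 711--734.

\bibitem{Hall} P. Hall, \emph{The Edmonton notes on nilpotent groups}, Queen Mary College Mathematics Notes, 1969.

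\bibitem{Hig} G. Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. (3) \textbf{10} (1960), 24--30.

\bibitem{HMR} E. Hrushovski, B. Martin and S. Rideau, \emph{Definable equivalence relations and zeta functions of groups}, with an appendix by R. Cluckers, J. Eur. Math. Soc. \textbf{20} (2018), 2467--2537.

\bibitem{Laz} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954), 101--190.

\bibitem{LGS} C. R. Leedham-Green and L. H. Soicher, \emph{Symbolic collection using Deep Thought}, LMS J. Comput. Math. \textbf{1} (1998), 9--24.

\bibitem{LM} A. Lubotzky and A. Mann, \emph{Powerful $p$-groups. I, II}, J. Algebra \textbf{105} (1987), 484--505 and 506--515.

\bibitem{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring. I, II}, Ann. of Math. (2) \textbf{94} (1971), 549--572 and 573--602.

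\bibitem{Seg} D. Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\bibitem{SS} D. Segal and A. Shalev, \emph{Profinite groups with polynomial subgroup growth}, J. London Math. Soc. (2) \textbf{55} (1997), 320--334.

\bibitem{Sims} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. (3) \textbf{15} (1965), 151--166.

\bibitem{SZ} A. Stasinski and M. Zordan, \emph{Rationality of representation zeta functions of compact $p$-adic analytic groups}, arXiv:2007.10694.

\bibitem{Sym} P. Symonds, \emph{Rank, coclass, and cohomology}, Int. Math. Res. Not. (2021), no.~22, 17399--17412.

\bibitem{Wei} T. Weigel, \emph{Exp and Log functors for the categories of powerful $p$-central groups and Lie algebras}, Habilitationsschrift, Freiburg, 1994.

\end{thebibliography}

\end{document}
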